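\documentclass{amsart}
\usepackage{amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem*{cor*}{Corollary}
\newtheorem{specthm}{Theorem}
\renewcommand{\thespecthm}{\Alph{specthm}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Laz}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fil}{\mathcal{F}}
\newcommand{\ida}{\mathfrak{a}}
\newcommand{\idb}{\mathfrak{b}}
\newcommand{\idm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qform}[1]{\langle #1\rangle}
\newcommand{\pform}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\chr}{char}

\begin{document}

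\title{The Killing form of $E_8$ determines an octonion algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every group of type $E_8$ over a field of characteristic different from 2, we prove that the reduced Killing form is, up to a constant, congruent modulo $I^4$ to a 3-fold Pfister form. Equivalently, 30 times the Rost invariant is a symbol. This Pfister form is a Witt invariant of $E_8$ that does not come from any orthogonal representation, which answers a question of Garibaldi. We also prove a criterion for a class in $H^3(k,\Z/2)$ to be a symbol.
\end{abstract}

\maketitle

An orthogonal representation of a split semisimple group attaches a quadratic form to every torsor under that group. Garibaldi computed these forms for type $A_1$ in \cite{Ga:SL2}. There they are all expressed in terms of one Pfister form, the norm of a quaternion algebra, and that norm itself comes from a representation. Restriction to subgroups of type $A_1$ then gave the Killing forms of a family of groups of type $E_8$ \cite{Ga:16}. For $E_8$ in general, he asked \cite[\S10]{Ga:E8}: \emph{Do the constants and the forms coming from representations generate the ring of Witt invariants?}

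We show that they do not. Every group of type $E_8$ turns out to carry a canonical 3-fold Pfister form, hence a canonical octonion algebra, and no representation produces it.

All fields have characteristic $\ne 2$. We write $W(k)$ for the Witt ring, $I^n$ for the powers of its fundamental ideal, and $e_n\colon I^n/I^{n+1}\to H^n(k,\Z/2)$ for the usual isomorphism. A \emph{symbol} in $H^3(k,\Z/2)$ is a class $(a)(b)(c)$, possibly zero; see \cite{EKM} for background.

Groups of type $E_8$ are the same as torsors under the split group, which we denote by $E_8$. Such a group $G$ has a Rost invariant $r(G)\in H^3(k,\Q/\Z(2))$, killed by 60, and a reduced Killing form $\kappa(G)$. The latter is the Killing form divided by 60, and it is nondegenerate in every characteristic. It is Witt-equivalent to $8=8\qform{1}$ when $G$ is split, and in general \cite[\S13]{Ga:16}
\[
\kappa(G)-8\in I^3\quad\text{and}\quad e_3(\kappa(G)-8)=30\,r(G).
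\]

\begin{specthm}[$\chr k\ne2$]\label{SYM}
For every group $G$ of type $E_8$ over $k$, the class $30\,r(G)$ is a symbol. That is, there is a unique $3$-fold Pfister form $\pi(G)$ such that
\[
\kappa(G)\equiv 8+\pi(G)\pmod{I^4}.
\]
\end{specthm}

The class $30\,r(G)$ is not always zero, because the Rost invariant of $E_8$ has order 60 \cite[Part II, 16.8]{GMS}. Nor can 30 be replaced by 15: for groups arising from Tits's construction, $15\,r(G)$ can be any sum of two symbols \cite[11.6]{Ga:16}.

For an orthogonal representation $V$ of $E_8$, write $q_V(G)$ for the form on $V$ twisted by $G$. Its Rost multiplier $n_V$ is divisible by 30. So Theorem \ref{SYM} describes all of these forms modulo $I^4$ by one octonion algebra:
\[
q_V(G)\equiv q_V(E_8)+\tfrac{n_V}{30}\,\pi(G)\pmod{I^4}.
\]
The norm of that algebra is not itself among them.

\begin{specthm}[$\chr F\ne2$]\label{WITT}
Over every field $F$, the Witt invariant $G\mapsto\pi(G)$ of $E_8$ lies outside the ring generated by $W(F)$ and the invariants $q_V$.
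\end{specthm}

Subtracting $\pi$ from the Killing form exposes a further invariant.

\begin{cor*}
Over an algebraically closed field of characteristic zero, $E_8$ has a nonzero normalized cohomological invariant with coefficients in $\Z/2$ and of degree $4$, $5$ or $6$.
\end{cor*}

We do not know which of the three degrees occurs. We also have no formula for the slots of $\pi(G)$, because the proof of Theorem \ref{SYM} is indirect. It uses algebraic cobordism with coefficients in $A=\overline{\F}_2[\eps]/(\eps^2)$, where $v_1\mapsto\eps$ and $v_2\mapsto1$. This is a first-order deformation of the second Morava $K$-theory $K(2)$. In \S\ref{ideal} we attach to each $\alpha\in H^3(k,\Z/2)$ an ideal $\ida(\alpha)\subseteq A$, defined by cycles on quadrics.

\begin{specthm}[$\chr k=0$]\label{CRIT}
A class $\alpha\in H^3(k,\Z/2)$ is a symbol if and only if $\ida(\alpha)\ne0$.
\end{specthm}

The closest earlier work concerns $K(2)$ itself. Sechin and Semenov \cite{SS} showed that it detects the vanishing of $e_3$ and of the Rost invariant, and Lavrenov and Petrov \cite{LP} showed that it distinguishes Rost invariants. Lavrenov and Sechin \cite{LS} attached an invertible $K(2)$-motive to each $\alpha$. They also announce a decomposition for $E_8$ into invertible motives of order at most 4, due to Wohlschlager, which overlaps with our Lemmas \ref{group} and \ref{bounds}(1). What is new here is that the deformation in the direction of $v_1$ detects symbols, and that it can be controlled for $E_8$. For the latter we use the coaction method of Petrov and Semenov \cite{PS}, Yagita's description of relations in Brown--Peterson cohomology \cite{Ya}, and Semenov's splitting theorem \cite{Se}.

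Theorem \ref{CRIT} is proved in \S\S\ref{conics}--\ref{crit.pf}, and Theorem \ref{SYM} in characteristic zero in \S\S\ref{flags}--\ref{sym.pf}. The short \S\ref{charp} extends it to prime characteristic, and \S\ref{witt.pf} contains the proofs of Theorem \ref{WITT} and the corollary.

\section{Symbols and conics}\label{conics}

This section involves no algebraic groups. The first lemma combines two classical facts about conics: the excellence of their function fields, whose proof we recall in the case needed, and Arason's computation of the kernel in degree 3.

\begin{lem}\label{conic}
Let $C$ be a smooth conic over $k$. If $\alpha\in H^3(k,\Z/2)$ becomes a symbol over $k(C)$, then $\alpha=e_3(\psi)$ for a form $\psi\in I^3$ of dimension at most $14$.
\end{lem}

\begin{proof}
Let $Q$ be the quaternion algebra of $C$, with norm form $n_Q$. The kernel of $H^3(k,\Z/2)\to H^3(k(C),\Z/2)$ consists of the classes $[Q]\cdot(c)$ \cite[5.4]{Ar}. So we may assume that $\alpha_{k(C)}=e_3(\pi)$ for an anisotropic 3-fold Pfister form $\pi$.

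The residues of $\alpha$ on $C$ vanish. Hence, over the completion at each closed point, $\pi$ is either hyperbolic or has unit slots. Therefore $\pi$ is the generic fiber of a nondegenerate quadratic form on a vector bundle $\mathcal E$ on $C$. Over $\bar k$, the bundle is a sum of line bundles $\mathcal O(n_i)$. The sum of those with $n_i>0$ is defined over $k$ and totally isotropic, so it is zero. By self-duality all $n_i$ vanish. Thus $\mathcal E$ is trivial and $\pi\cong\rho_{k(C)}$ for an 8-dimensional form $\rho$ over $k$.

The discriminant of $\rho$ is trivial, and its Clifford invariant is $0$ or $[Q]$. In the first case, $\alpha=e_3(\rho)+[Q]\cdot(c)$ for some $c$. This is a sum of two symbols, and the difference of the pure parts of their Pfister forms has dimension 14. In the second case,
\[
\alpha=e_3(\rho-n_Q)+[Q]\cdot(c)=e_3(\rho-\qform{c}n_Q)
\]
for some $c$, and the last form has dimension 12.
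\end{proof}

\begin{lem}\label{twelve}
If $\alpha\in H^3(k,\Z/2)$ is not a symbol, then over some extension of $k$ it equals $e_3(\varphi)$ for an anisotropic $12$-dimensional form $\varphi\in I^3$.
\end{lem}

\begin{proof}
As $\alpha$ is a sum of symbols, it is killed by a finite tower of function fields of conics. Replace $k$ by the last field in the tower over which $\alpha$ is not a symbol. By Lemma \ref{conic}, $\alpha=e_3(\psi)$ with $\psi\in I^3$ anisotropic of dimension at most 14. Anisotropic forms in $I^3$ of dimension less than 12 are zero or similar to 3-fold Pfister forms, so $\dim\psi$ is 12 or 14.

Suppose it is 14. By Karpenko's theorem \cite[79.4]{EKM}, the first Witt index $i_1$ of $\psi$ is such that $i_1-1$ is the remainder of 13 modulo 1, 2, 4 or 8. So $i_1$ is 1, 2 or 6. There are no anisotropic forms in $I^3$ of dimension 10 or 2, hence $i_1=1$. Take for $\varphi$ the anisotropic part of $\psi$ over its function field.
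\end{proof}

\section{The ideal $\ida(\alpha)$}\label{ideal}

\emph{Fields have characteristic zero until the end of \S\ref{sym.pf}.} We write $\Omega^*$ for algebraic cobordism \cite{LM}, $\Laz_n$ for the part of its coefficient ring $\Laz$ in dimension $n$, and $\Ch^*$ for Chow groups modulo 2. Brown--Peterson cohomology $BP^*$ is obtained from $\Omega^*$ by the usual change of coefficients $\Laz\to\Z_{(2)}[v_1,v_2,\ldots]$.

Put $\F=\overline{\F}_2$ and $A=\F[\eps]/(\eps^2)$. Map $\Laz$ to $A$ by $v_1\mapsto\eps$, $v_2\mapsto1$, and $v_i\mapsto0$ for $i\ge3$. Define
\[
A(Y):=\Omega^*(Y)\otimes_\Laz A\quad\text{and}\quad K(Y):=A(Y)/\eps A(Y).
\]
These theories have localization sequences and are homotopy invariant. In $A$, the class of $\PP^1$ is $\eps$, and the image of $\Laz_2$ is zero. The class of a smooth 3-dimensional quadric is 1, because its characteristic number $s_3$ is $-6$.

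For smooth connected $Y$, the \emph{rank} $A(Y)\to A$ is restriction to the generic point, and its kernel is nilpotent. For projective $Y$, we write $\deg$ for the push-forward to a point. A class on $\overline Y=Y_{\bar k}$ is \emph{rational} if it comes from $Y$.

Let $q\in I^3$ be a form of dimension $2m\ge8$, and let $X_q$ be its projective quadric. Then $\Omega^*(\overline X_q)$ has a basis
\[
1,h,\ldots,h^{m-1},\ \ell_0,\ldots,\ell_{m-1},
\]
where $h$ is the hyperplane class and $\ell_j$ is the class of a linear subspace of dimension $j$. Let
\[
\tau\colon A(\overline X_q)\to A
\]
be the coefficient of $\ell_{m-1}$. Its kernel is $A\cdot1+hA(\overline X_q)$. Since $2=0$ in $A$, it does not depend on the choice of $\ell_{m-1}$. Define $\ida(q)\subseteq A$ to be the ideal of values of $\tau$ on rational classes.

\begin{lem}\label{formal}
\begin{enumerate}
\item Adding a hyperbolic plane to $q$ does not change $\ida(q)$.
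\item $\ida(q)\,\ida(q')\subseteq\ida(q\oplus q')$.
\item If $q$ is similar to a $4$-fold Pfister form, then $\ida(q)=A$. If it is similar to a $3$-fold Pfister form, then $\eps\in\ida(q)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The larger quadric $X'$ has a rational point $x$. Its tangent hyperplane section at $x$ is a cone over $X_q$, with complement an affine space. The cone is resolved by a $\PP^1$-bundle over $X_q$. Pulling back to this bundle and pushing forward gives $j\colon A(X_q)\to A(X')$. By localization, $A(X')$ is spanned by $1$, $[x]$ and the image of $j$. Modulo $[x]$ we have $j(h^i)=h^{i+1}$ and $j(\ell_i)=\ell_{i+1}$. So $\tau\circ j=\tau$, while $\tau$ kills $1$ and $[x]$.

(2) Let $\widehat X_q$ be the affine cone $q=0$. By localization,
\[
A(\widehat X_q)/A\cdot[0]=A(\widehat X_q\setminus0)=A(X_q)/hA(X_q).
\]
The vertex and the blow-up of the vertex give rational classes. Hence $c\in\ida(q)$ if and only if $c[L]$ is rational on $\widehat X_q$, where $L$ is a maximal totally isotropic subspace over $\bar k$. Now push forward external products along $\widehat X_q\times\widehat X_{q'}\subset\widehat X_{q\oplus q'}$.

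(3) Vishik and Yagita \cite[Th.~3.5]{VY} proved that, on the quadric of an $n$-fold Pfister form, every multiple of $v_i$ with $i\le n-2$ is rational.
\end{proof}

The ideal $I^4$ is additively generated by forms similar to 4-fold Pfister forms. So Lemma \ref{formal} shows that $\ida(q)$ depends only on $\alpha=e_3(q)$, and we denote it by $\ida(\alpha)$. It can only grow under field extension.

\section{Proof of Theorem \ref{CRIT}}\label{crit.pf}

The following proposition is related to the torsion in $\CH^3$ of such quadrics, found in \cite{Iz}. We give a direct proof, by a parity argument with Steenrod operations of the kind used by Karpenko and Vishik.

\begin{prop}\label{obstruct}
If $\varphi\in I^3$ is anisotropic of dimension $12$, then $\ida(\varphi)=0$.
\end{prop}

\begin{proof}
Put $X=X_\varphi$, of dimension 10. By Springer's theorem, all zero-cycles on $X$ have even degree. The $\Laz$-module $\Omega^*(X)$ is generated by any homogeneous elements whose images generate $\CH^*(X)$. For $z\in\Omega^d(X)$, the coefficient of $\ell_5$ lies in $\Laz_{5-d}$, so $\tau(z)=0$ if $d>5$ or $d=3$. For $d\le2$, the group $\CH^d(X)$ is generated by $h^d$ \cite[6.1]{Ka}, and $\tau(h^d)=0$. For $d=5$, the coefficient is an even integer, as one sees from the degree of $zh^5$.

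It remains to treat $z\in\Omega^4(X)$. After subtracting multiples of $h^4$ and $h^5$, we have
\[
z_{\bar k}=\sum_{j=0}^5u_j\ell_j\quad\text{with }u_j\in\Laz_{6-j}.
\]
We must show that $u_5$ is an even multiple of $[\PP^1]$.

For a projective morphism $f\colon Y\to X$ with $Y$ smooth, put $N_f=f^*T_X-T_Y$. Pushing forward all Chern monomials of $N_f$ gives the total Landweber--Novikov operation $\Omega^*(X)\to\CH^*(X)[b_1,b_2,\ldots]$. It sends $u_j$ to its collection of Chern numbers, and $\ell_j$ to $\ell_j$ plus a combination of the $\ell_i$ with $i<j$. An odd multiple of $\ell_j$ is never rational, because $h^j\ell_j$ is a point. By descending induction on $j$, all Chern numbers of $u_j$ are therefore even. That is, $u_j$ lies in the ideal generated by 2 and certain classes of dimensions $2^i-1$ \cite{La}.

Let $\chi\colon\Laz\to\Z$ be the ring homomorphism $[U]\mapsto\deg c_{\dim U}(-T_U)$. It takes even values in positive dimension. The elements $u_1,u_2,u_4$ have dimensions $5,4,2$, which are not of the form $2^i-1$. Hence
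\begin{equation}\label{mod4}
\chi(u_1)\equiv\chi(u_2)\equiv\chi(u_4)\equiv0\pmod4.
\end{equation}

Let $w\in\CH_1(X)$ be the value on $z$ of the operation $[f]\mapsto f_*c_5(N_f)$. Modulo 2, it is the fifth Steenrod operation applied to a cycle of codimension 4, so it is zero \cite[\S61]{EKM}. Thus $w$ is divisible by 2, and $\deg(hw)\equiv0\pmod4$. Computing over $\bar k$ gives
\[
\deg(hw)=\sum_{j=1}^5\chi(u_j)\,n_j,
\]
where $n_j$ is the coefficient of $h^{j-1}$ in $(1+h)^{11-j}(1+2h)^{-1}$, the total Chern class of the normal bundle of $\PP^j$ in $\overline X$. Here $n_3\equiv\binom82$ is even and $n_5\equiv\binom64$ is odd. With \eqref{mod4}, we find that 4 divides $\chi(u_5)$. Since $\chi(\PP^1)=-2$, this is what we wanted.
\end{proof}

If $\alpha$ is a symbol, then $\eps\in\ida(\alpha)$ by Lemma \ref{formal}(3). If it is not, then $\ida(\alpha)$ vanishes over some extension of $k$ by Lemma \ref{twelve} and Prop.~\ref{obstruct}, so it vanishes over $k$. This proves Theorem \ref{CRIT}.\hfill$\qed$

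\section{Cycles on the flag variety}\label{flags}

In this section, $G$ is one of the split groups $E_8$ and $\Spin_{12}$, and $B$ is a Borel subgroup. Put
\[
M:=A(G/B),\qquad M_0:=K(G/B),\qquad H:=K(G).
\]
The $A$-module $M$ is free, and none of these depends on the base field. We write $m_0$ for the image in $M_0$ of $m\in M$. Let $R\subseteq M$ be the subalgebra generated by the first Chern classes of line bundles. Let $R_+$ be its ideal of elements of rank zero, and $R_0$ its image in $M_0$.

Up to an affine bundle, $G$ is a torsor over $G/B$ under a split torus. Hence $A(G)=M/R_+M$, and $K(G\times Y)=H\otimes K(Y)$ for smooth $Y$. So $H$ is a finite-dimensional local Hopf algebra, and the group scheme $\Spec H$ acts on $K(Y)$ for every smooth $G$-variety $Y$, compatibly with products and with equivariant pull-backs and push-forwards \cite{PS}. The quotient map $p\colon M_0\to H$ is equivariant.

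If $Y$ is cellular and $E$ is a $G$-torsor, the twist of $Y$ by $E$ becomes isomorphic to $Y$ over $\bar k$. So we may speak of classes in $A(Y)$ that are \emph{rational for $E$}. Chern classes of equivariant line bundles, and classes of equivariant projective morphisms from smooth varieties, are rational for every $E$. Their images in $K(Y)$ are invariant.

For the \emph{generic torsor}, namely the generic fiber of $\GL_n\to\GL_n/G$, the rational classes in $M$ are exactly the elements of $R$. Indeed, $A(\GL_n/B)$ is generated by Chern classes of line bundles, and it maps onto $A(E/B)$ by localization.

Finally, $\Spin_{12}$ is the derived group of a Levi subgroup of $E_8$. Its flag variety is the fiber of a Zariski-locally trivial fibration of $E_8/B$. Therefore
\begin{equation}\label{onto}
A(E_8)\to A(\Spin_{12})\quad\text{is surjective.}
\end{equation}

\begin{lem}\label{group}
$H$ is the group algebra $\F[\Lambda]$ of a finite abelian group $\Lambda$.
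\end{lem}

\begin{proof}
By \eqref{onto}, we may assume that $G=E_8$. Let $E$ be the generic torsor, over a field $k$, and put $X=E/B$. We first show that $K(X)$ contains a class of nonzero degree.

Let $Y$ be a smooth 3-dimensional quadric or the spectrum of an extension of odd degree, so that $1\in K(Y)$ has nonzero degree. Suppose that $X_{k(Y)}$ carries a class of nonzero degree. Extend it to $X\times Y$. Its push-forward to $Y$ has nonzero rank, so is invertible, and we can arrange that it is 1. Its push-forward to $X$ then has nonzero degree.

We may therefore pass to a limit $k'$ of towers of function fields of 3-dimensional quadrics, over which all 5-dimensional forms are isotropic. Then $H^n(k',\Z/2)=0$ for $n\ge3$, so the 2-primary part of the Rost invariant vanishes. In that situation, Semenov \cite[Th.~8.7]{Se} constructed a class in $H^5(k',\Z/2)$ that is zero if and only if the group splits over an extension of odd degree. So $X$ has a point of odd degree over $k'$, and the claim follows.

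Thus $R_0$ contains an element of degree 1. It is invariant, so the trivial module is a direct summand of $M_0$. On the other hand, $\Spec H$ acts freely on the local scheme $\Spec M_0$, because the orbit map of its closed point is the closed immersion given by $p$. Consequently $M_0$ is free over its ring of invariants $M_0^{\mathrm{inv}}$, and
\[
M_0\otimes_{M_0^{\mathrm{inv}}}M_0\cong H\otimes M_0
\]
\cite[III, \S2, 6.1]{DG}. It follows that $M_0$ is an injective module for $\Spec H$. Hence so is the trivial module, and $\Spec H$ is linearly reductive. Being connected, it is diagonalizable by Nagata's theorem \cite[IV, \S3, 3.6]{DG}.
\end{proof}

The action is thus a grading $M_0=\bigoplus_{g\in\Lambda}M_0^g$. Choose $u_g\in M_0^g$ with $p(u_g)=g$; it is a unit. The kernel of $p$ is generated by the image of $R_+$, which lies in $M_0^1$ and is nilpotent. So
\[
M_0^1=R_0\quad\text{and}\quad M_0^g=u_gR_0.
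\]
The degree map is invariant, hence it is nonzero on $R_0$. We fix $f\in R$ with $\deg f=1$.

For $m\in M$, the element $\eps m$ depends only on $m_0$, and it determines $m_0$. Put
\[
N:=\{m_0\mid\eps m\in R\}\subseteq M_0,
\]
and let $\idb\subseteq H$ be the kernel of the map $H\to A(G)$ given by multiplication by $\eps$.

\begin{lem}\label{S}
There is a subset $S\subseteq\Lambda$, containing $1$, such that $N=\bigoplus_{g\in S}M_0^g$. The ideal $\idb$ is generated by the $g-1$ with $g\in S$. In particular,
\[
\eps A(G)\cong H/\idb=\F[\Lambda/\langle S\rangle].
\]
\end{lem}

\begin{proof}
Consider the equivariant Bott--Samelson resolutions $Z_w$ of the $G$-orbit closures in $G/B\times G/B$. Their classes are invariant, and they form a basis of $M_0\otimes M_0$ as a module over the first factor. So the invariants in $M_0\otimes M_0$ are the $R_0$-linear combinations of the $[Z_w]$. By Poincar\'e duality, these act as the endomorphisms of $M_0$ that preserve the grading. Each of them lifts to a correspondence that is rational for the generic torsor. Such a correspondence preserves $R$, so its reduction preserves $N$. Therefore $N$ is a sum of some of the $M_0^g$. Clearly it contains $R_0$.

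Lift $u_g$ to $\tilde u_g\in M$. If $g\in S$, then $\eps(\tilde u_g-1)\in R_+$, so $g-1\in\idb$. Conversely, suppose that $\eps m\in R_+M$. The $\tilde u_g$ generate $M$ over $R$, so
\[
\eps m=\sum_gc_g\tilde u_g\quad\text{with }c_g\in R_+.
\]
Reducing modulo $\eps$ and using the grading, we get $c_g=\eps n_g$, where $(n_g)_0$ lies in $N$ and has rank zero. Then $m_0=\sum(n_g)_0u_g$, and each $p((n_g)_0)$ is a linear combination of the $s-1$ with $s\in S$.
\end{proof}

Now let $V$ be an orthogonal representation of $G$ whose quadratic form is hyperbolic of dimension at least 8, and let $X_V$ be its quadric. The representation lifts to $\Spin(V)$, so every twist ${}_EV$ lies in $I^3$. The kernel of $\tau\colon K(X_V)\to\F$ is generated by the invariant classes $1$ and $h$ in the way described in \S\ref{ideal}, so it is stable under $\Spec H$. Let $g_V\in\Lambda$ be the character by which $\Spec H$ acts on the quotient.

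\begin{prop}\label{rational}
If $g_V\in S$, then $\eps\in\ida({}_EV)$ for every $G$-torsor $E$.
\end{prop}

\begin{proof}
By the fixed point theorem, $V$ has a maximal totally isotropic subspace $L$ stable under $B$. Let $z\in M\otimes_AA(X_V)$ be the class of $G\times^B\PP(L)\subset G/B\times X_V$, and put $u:=(1\otimes\tau)(z)\in M$. Restricting to the base point of $G/B$ shows that $u$ has rank 1, so it is a unit. The reduction of $z$ is invariant, hence $u_0^{-1}\in M_0^{g_V}$. By hypothesis, $\eps u^{-1}$ lies in $R$.

The class $f\cdot\eps u^{-1}\cdot z$ is therefore rational for $E$. So is its push-forward to $X_V$, on which $\tau$ takes the value $\deg(f\eps u^{-1}u)=\eps$.
\end{proof}

\section{Computations}\label{comp}

We now take $G=E_8$ and recall its mod 2 cohomology; see \cite{Kac}, \cite[Ch.~VII]{MT} and \cite{Th}. The ring $H^*(G(\mathbb C),\F_2)$ has one generator $x_i$ in each of the degrees
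\[
i=3,\ 5,\ 9,\ 15,\ 17,\ 23,\ 27,\ 29.
\]
We may and do choose the generators to be transgressive in the fibration $G\to G/T\to BT$, where $T$ is a maximal torus. Let $\idm$ be the augmentation ideal. Modulo $\idm^2$,
\begin{gather*}
\Sq^2x_3\equiv x_5,\qquad\Sq^4x_5\equiv x_9,\qquad\Sq^8x_9\equiv\Sq^2x_{15}\equiv x_{17},\\
\Sq^8x_{15}\equiv x_{23},\qquad\Sq^4x_{23}\equiv x_{27}.
\end{gather*}
The first two are equalities, for degree reasons. The ring $\Ch^*(G)$ is the subring generated by $y_i:=x_i^2\in\Ch^i(G)$ for $i=3,5,9,15$:
\[
\Ch^*(G)=\F_2[y_3,y_5,y_9,y_{15}]/(y_3^8,y_5^4,y_9^2,y_{15}^2).
\]
Modulo $\idm^3$, the classes $y_9$ and $y_{15}$ are nonzero.

Write $Q_i$ for the Milnor operations. The next lemma is Yagita's \cite[Cor.~3.2]{Ya}; we include the argument.

\begin{lem}\label{yagita}
Let $x$ be one of the generators, of degree $2d-1$. There is a relation
\[
2z_0+v_1z_1+v_2z_2+\cdots=0
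\]
in the algebraic $BP^*(G)$, where $z_i\in BP^{d+2^i-1}(G)$ reduces to $Q_ix$ in $\Ch^*(G)$.
\end{lem}

\begin{proof}
Algebraic and topological $BP$-cohomology agree on the cellular variety $G/B$, and $BP^*(G)$ is the quotient by the first Chern classes. Lift the transgression of $x$ to a polynomial $b$ in these classes. It vanishes in $\Ch^*(G/B)$, so $b=\sum v_iz_i$ in $BP^*(G/B)$, with $v_0=2$. This gives the relation.

To identify the $z_i$, let $\mathcal I$ be the fiber of the Thom map $BP\to H\F_2$, with boundary map $\partial$. The operation $Q_i$ is the Bockstein associated with $v_i$. That is, $Q_i=\rho_i\partial$, where $\rho_i$ is a $BP$-linear map from $\mathcal I$ to a suspension of $H\F_2$ sending $v_j$ to $\delta_{ij}$. As $G/T$ has no odd cohomology, $b$ lifts uniquely to $\mathcal I^*(G/T)$. By the definition of transgression, the lift restricts to $\partial x$ on $G$. Apply $\rho_i$.
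\end{proof}

In particular, each $Q_ix$ lies in $\Ch^*(G)$. We need four of them:
\begin{equation}\label{milnor}
Q_2x_3=y_5,\qquad Q_2x_5=y_3^2,\qquad Q_1x_{15}\equiv y_9,\qquad Q_2x_{23}\equiv y_{15},
\end{equation}
where the congruences are modulo decomposable elements of $\Ch^*(G)$.

To verify these, use $Q_1=[\Sq^2,\Sq^1]$ and $Q_2=[\Sq^4,Q_1]$. The Adem relations give $Q_1x_3=x_3^2$, $Q_1x_5=0$ and $Q_1x_9=x_3^4$. So $Q_2x_3=\Sq^4(x_3^2)=x_5^2$ and $Q_2x_5=Q_1x_9=x_3^4$.

For the other two, work modulo $\idm^3$. Decomposable classes of odd degree lie in $\idm^3$. So do $\Sq^1x_{15}$, $Q_1x_{23}$ and $\Sq^1x_{27}$, since they belong to $\Ch^8$, $\Ch^{13}$ and $\Ch^{14}$. Hence
\[
Q_1x_{15}\equiv\Sq^1\Sq^8x_9=x_9^2,\qquad Q_2x_{23}\equiv\Sq^1\Sq^2\Sq^4\Sq^8x_{15}=\Sq^{15}x_{15}=x_{15}^2.
\]

Let $\Fil^i\subseteq A(G)$ be the $A$-submodule generated by the images of $BP^j(G)$ for $j\ge i$, and let $\Fil^iH$ be its image in $H$. These filtrations are finite and multiplicative. The graded ring of $H$ is a quotient of $\Ch^*(G)\otimes\F$.

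\begin{lem}\label{bounds}
\begin{enumerate}
\item The graded ring of $H$ is a quotient of $\F[y_3,y_9]/(y_3^2,y_9^2)$. In particular, $|\Lambda|\le4$.
\item $\Fil^4H\subseteq\idb$.
\end{enumerate}
\end{lem}

\begin{proof}
Lift each $y_i$ to $BP^i(G)$. The monomials in the $y_i$ generate $BP^*(G)$ as a module. So the image in $A(G)$ of an element of $BP^d(G)$ is a sum of monomials of degrees $d,d+3,d+6,\ldots$ and of $\eps$ times monomials of degrees $d+1,d+4,\ldots$. Note that \emph{a monomial whose degree is not divisible by $3$ is a multiple of $y_5$}.

In $A(G)$, the relation in Lemma \ref{yagita} reads $\eps z_1+z_2=0$. We apply it four times, using \eqref{milnor}.

For $x=x_3$, we have $z_1\in\Fil^3$, and $z_2$ is $y_5$ times a unit, modulo $\eps\Fil^6$. Therefore
\begin{equation}\label{y5}
y_5\in\eps\Fil^3.
\end{equation}
In particular $y_5=0$ in $H$. For $x=x_5$, reducing modulo $\eps$ gives
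\begin{equation}\label{y3}
y_3^2\in\Fil^9H.
\end{equation}
For $x=x_{23}$, we find that $y_{15}$ is a polynomial in $y_3,y_5,y_9$ in the graded ring of $H$. This proves (1).

Finally take $x=x_{15}$. The only monomials of degree 9 are $y_9$ and $y_3^3$, so \eqref{y3} gives $\eps z_1\equiv\eps y_9$ modulo $\eps\Fil^{12}$. The element $z_2$ has degree 11. Modulo $\eps\Fil^{12}$, it is a sum of terms $y_5m$, where $m$ is $y_3^2$ or a monomial of degree at least 9. These lie in $\eps\Fil^{12}$ by \eqref{y5} and \eqref{y3}. Thus $\eps y_9\in\eps\Fil^{12}$. The graded ring of $H/\idb$ is therefore spanned by $1$ and $y_3$, which proves (2).
\end{proof}

\section{Proof of Theorem \ref{SYM} in characteristic zero}\label{sym.pf}

We keep the notation $H,\Lambda,S,\idb$ for $E_8$, and use primes for $\Spin_{12}$. The point is that $\Spin_{12}$ forces $S$ to be a subgroup.

The Chow ring of $\Spin_{12}$ modulo 2 is an exterior algebra on generators of degrees 3 and 5 \cite{Kac}, so $\Fil^9H'=0$. By \eqref{onto} and Lemma \ref{bounds}(1), we get $|\Lambda'|\le2$. Let $V'$ be the 12-dimensional vector representation. Some twist of $V'$ is anisotropic, for example $\pform{t}$ times a generic Albert form. By Propositions \ref{obstruct} and \ref{rational}, $g_{V'}$ is not in $S'$. Hence $|\Lambda'|=2$ and $S'=\{1\}$, and Lemma \ref{S} gives $\dim_\F\eps A(\Spin_{12})=2$.

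By \eqref{onto} and Lemma \ref{S} again, $\langle S\rangle$ has index at least 2 in $\Lambda$. Since $|\Lambda|\le4$, the group $\langle S\rangle$ has order at most 2. As $1\in S$, we conclude that
\begin{equation}\label{subgroup}
S=\langle S\rangle.
\end{equation}

Now let $V$ be the orthogonal sum of the adjoint representation of $E_8$, with the reduced Killing form, and the trivial representation with the form $8\qform{-1}$. It is hyperbolic, and its twist by a group $G$ of type $E_8$ has Witt class $\kappa(G)-8$.

The action on $X_V$ factors through $\Spin(V)$. So $g_V$ is the pull-back of an element of rank 1 in $K(\Spin(V))$. For this spin group, $\Ch^1$ and $\Ch^2$ vanish, and $\Ch^3$ is spanned by the square of the cohomology generator of degree 3 \cite{Kac}. That generator pulls back to $30x_3=0$. It follows that $g_V-1\in\Fil^4H$.

By Lemma \ref{bounds}(2), $g_V-1$ lies in $\idb$. Hence $g_V\in\langle S\rangle$ by Lemma \ref{S}, and $g_V\in S$ by \eqref{subgroup}. Prop.~\ref{rational} now gives
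\[
\eps\in\ida(30\,r(G))
\]
for every $G$, so $30\,r(G)$ is a symbol by Theorem \ref{CRIT}. Pfister forms that are 3-fold and congruent modulo $I^4$ are isomorphic, which gives the uniqueness of $\pi(G)$.\hfill$\qed$

\section{Theorem \ref{SYM} in prime characteristic}\label{charp}

Suppose that $k$ has odd characteristic. Choose a complete discrete valuation ring $\mathcal O$ with residue field $k$, uniformizer $\varpi$, and fraction field $k_1$ of characteristic zero. Since $E_8$ is smooth, the torsor defining $G$ lifts to $\mathcal O$. The reduced Killing form of the lift $\mathcal G$ is nondegenerate over $\mathcal O$ and reduces to $\kappa(G)$.

There is a ring homomorphism $W(k_1)\to W(k)$ sending $\qform{u\varpi^n}$ to $\qform{\bar u}$ for units $u$. It sends $n$-fold Pfister forms to $n$-fold Pfister forms, and it sends $\kappa(\mathcal G_{k_1})$ to $\kappa(G)$. Apply it to the congruence of Theorem \ref{SYM} over $k_1$.\hfill$\qed$

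\section{Proof of Theorem \ref{WITT}}\label{witt.pf}

Every element of the ring generated by $W(F)$ and the $q_V$ is again of the form $q_V$, where $V$ need not be irreducible. Suppose that $q_V=\pi$ as Witt invariants. We may assume that $F$ is algebraically closed.

Let $P$ be the root lattice, with roots of squared length 2. By the functoriality of the Rost invariant \cite[Part II]{GMS},
\[
e_3(q_V(G))=n_V\,r(G),\quad\text{where}\quad16\,n_V=\sum_{\mu\in P}(\dim V_\mu)\,(\mu,\mu).
\]
The 2-primary part of the Rost invariant has order 4, so $n_V\equiv30\equiv2\pmod4$.

The weights $\mu$ with $(\mu,\mu)\equiv2\pmod4$ fill out 120 classes in $P/2P$. These are the classes of the roots, and the Weyl group permutes them transitively. Fix one such class $c$. Since $\mu$ and $-\mu$ are in the same class, $V_c:=\bigoplus_{\mu\in c}V_\mu$ has even dimension, say $2m$. The weights in the 120 classes contribute $32m$ modulo 64 to $16\,n_V$.

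Every other nonzero weight has $(\mu,\mu)$ divisible by 4. Its orbit has size divisible by 16, because $2^{14}$ divides the order of the Weyl group, whereas $2^{11}$ does not divide the order of any proper parabolic subgroup. So these weights contribute 0 modulo 64. Therefore \emph{$m$ is odd}.

Let $\theta\in E_8(F)$ be a Chevalley involution, which inverts a maximal torus $T$. Put $D:=T[2]\times\langle\theta\rangle\cong\mu_2^9$. Let $G$ be the group obtained from the generic $D$-torsor, over $k=F(t_1,\ldots,t_8,s)$, where $s$ corresponds to $\theta$.

Over $k(\sqrt s)$ the torsor comes from $T$, so $G$ splits there. Hence $2\,r(G)=0$ and $\pi(G)$ is hyperbolic.

On the other hand, $q_V(G)$ is a diagonal form in which each square-free monomial in $t_1,\ldots,t_8,s$ appears as often as the corresponding character of $D$ appears in $V$. The involution $\theta$ interchanges $V_\mu$ and $V_{-\mu}$, so each of its eigenspaces on $V_c$ has dimension $m$. Thus some monomial appears an odd number of times. By Springer's theorem on valued fields, $q_V(G)$ is not hyperbolic. This contradiction proves Theorem \ref{WITT}.\hfill$\qed$

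\begin{proof}[Proof of the corollary]
The Witt invariant $\kappa-8-\pi$ takes values in $I^4$. Consider a group given by Tits's construction from Pfister forms $\gamma_3$, $\phi_3$ and $\phi_5$, where $\phi_3$ divides $\phi_5$. As the base field is algebraically closed, the formula in \cite[13.2]{Ga:16} becomes
\[
\kappa-8=\gamma_3(\phi_5-\phi_3).
\]
So $\pi=0$ for these groups, and for generic $\gamma_3$ and $\phi_3$ the value of our invariant is not in $I^7$. Let $n$ be the largest integer such that all values of $\kappa-8-\pi$ lie in $I^n$. Then $4\le n\le6$, and $e_n(\kappa-8-\pi)$ is the required invariant.
\end{proof}

\end{document}
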